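\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{context}[theorem]{Context}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\rest}{{\restriction}}
\newcommand{\step}[1]{\par\medskip\noindent$(*)_{#1}$\ }
\newcommand{\why}{\par\smallskip\noindent[Why? }

\title{Arhangel'skii's problem: weight $\aleph_1$, and the GCH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from a supercompact cardinal, Shelah forced a compact Hausdorff space in which every colouring of the points by countably many colours is constant on a Cantor set. We show that the space can be the Cantor cube of weight $\aleph_1$, with $\aleph_\omega$ colours, in a model of CH and $2^{\aleph_1}=\aleph_{\omega+1}$. We then answer his question of what happens under GCH: there is no such space, even for two colours. More precisely, if $2^\theta<\theta^{+\omega}$ for all infinite $\theta$, then every Tychonoff space can be divided into continuum many sets, each meeting every Cantor set. No form of square is assumed. For metrizable spaces the singular cardinals hypothesis suffices.
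\end{abstract}

\maketitle

\section*{Annotated content}

\noindent\S1\quad Counterexamples of small weight
\begin{quote}
[From a family of sets with pairwise finite intersections, indexed by a stationary subset of $\lambda$, we force $X\subseteq 2^\kappa$ of cardinality $\lambda$ such that every subset of cardinality $\lambda$ includes a copy of every small zero-dimensional space.]
\end{quote}
\S2\quad The optimal example, from a supercompact
\begin{quote}
[We get the consistency of $2^{\omega_1}\to({}^\omega2)^1_{\aleph_\omega}$, and note that no parameter can be improved.]
\end{quote}
\S3\quad The positive answer under GCH
\begin{quote}
[A Tychonoff counterexample requires $2^\theta\ge\theta^{+\omega+1}$ for some infinite $\theta$, which is the gap used in \S2. A metrizable one requires SCH to fail. For arbitrary Hausdorff spaces we reach only cardinality $\cc^{+\omega^2}$.]
\end{quote}
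\S4\quad Doing without square
\begin{quote}
[We prove the lemma which carries the induction of \S3 past singular cardinals of countable cofinality, and list what remains open.]
\end{quote}

\section{Counterexamples of small weight}

Arhangel'skii asked whether every compact Hausdorff space is the union of two sets neither of which includes a Cantor set; see \cite[\S1]{Sh666}. The main theorem of Shelah \cite[Theorem 1.2]{Sh668} turns a suitable almost disjoint family into a forcing which adds a counterexample. There each member of the family brings its own open sets, so the basis obtained is as large as the family.

In Theorem \ref{force} the weight is at most $\kappa$, however large the family is. Also, the family need not be free, one space serves all the targets $Y$, and any number $<\lambda$ of colours is allowed. This last improvement is sketched in the concluding remarks of \cite[\S4]{Sh668}. We consider only finite intersections and Tychonoff targets, whereas Shelah's theorem also allows larger intersections and Hausdorff targets.

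The plan of the proof is Shelah's: conditions promise that certain almost disjoint sets will be copies of $Y$, and conditions are amalgamated along a free set. The order on conditions adapts \cite[Claim 2.6]{Sh668}, and the use of diamond in $(*)_0$ adapts the remarks just mentioned.

\begin{definition}
1) $X\to(Y)^1_\tau$ means that every function from $X$ to $\tau$ is constant on a closed subspace homeomorphic to $Y$.

2) A \emph{Cantor set} is a space homeomorphic to ${}^\omega2$, and $\cc=2^{\aleph_0}$. We say that $X$ \emph{splits} if it has a partition into $\cc$ sets, each of which meets every Cantor set in $X$. This implies $X\nrightarrow({}^\omega2)^1_2$.
\end{definition}

Powers of spaces carry the product topology. In forcing, $p\le q$ means that $q$ is stronger. Throughout, $\chi$ is a large enough regular cardinal.

\begin{theorem}\label{force}
Assume
\begin{enumerate}
\item[(A)] $\aleph_0\le\theta<\kappa=\kappa^{<\kappa}$ and $\kappa^+<\lambda=\cf(\lambda)$;
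\item[(B)] $S\subseteq\lambda$ is stationary, $A_\delta\in[\delta]^\theta$ for $\delta\in S$, and $A_\delta\cap A_{\delta'}$ is finite for $\delta\ne\delta'$;
\item[(C)] $\diamondsuit_S$;
\item[(D)] $K$ is $\{0,1\}$ or $[0,1]$.
\end{enumerate}
Then there is a $\kappa^+$-c.c.\ forcing $P$ of cardinality $\le\lambda^{<\kappa}$, adding no sequences of ordinals of length $<\kappa$, such that in $V^P$ some $X\subseteq K^\kappa$ of cardinality $\lambda$ satisfies:
\begin{enumerate}
\item[$\boxtimes$] if $\varepsilon<\kappa$, $Y\subseteq K^\varepsilon$ and $|Y|\le\theta$, then every subset of $X$ of cardinality $\lambda$ includes a copy of $Y$ which is closed in $X$.
\end{enumerate}
In particular $X\to(Y)^1_\tau$ for all such $Y$ and all $\tau<\lambda$.
\end{theorem}

\begin{remark}\label{diamond}
Clause (C) costs nothing. Adding a Cohen subset of $\lambda$ forces $\diamondsuit_S$ and preserves (A) and (B). It also preserves GCH.
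\end{remark}

\begin{proof}[Proof of \ref{force}]
We first modify the family.

\step0 There are $S'\subseteq S$ and, for $\delta\in S'$, a set $B_\delta\in[\delta]^{\le\kappa}$ and a function $e_\delta:B_\delta\to A_\delta$, such that:
\begin{enumerate}
\item[(a)] $e_\delta[B_\delta\cap B_{\delta'}]$ is finite whenever $\delta'<\delta$ are in $S'$;
\item[(b)] if $e$ is a partial function from $\lambda$ to $\lambda$ whose fibres have cardinality $\le\kappa$, then $e_\delta=e\rest e^{-1}[A_\delta]$ for some $\delta\in S'$.
\end{enumerate}
\why Let $\langle R_\delta:\delta\in S\rangle$ be a diamond sequence for subsets of $\lambda\times\lambda$. Let $e_\delta=R_\delta\cap(\delta\times A_\delta)$, and let $B_\delta$ be its domain. By recursion, put $\delta$ in $S'$ if $e_\delta$ is a function, $|B_\delta|\le\kappa$, and (a) holds for all $\delta'\in S'\cap\delta$.

Given $e$, for stationarily many $\delta\in S$ we have $R_\delta=e\cap(\delta\times\delta)$ and $e^{-1}[\delta]\subseteq\delta$, hence $e_\delta=e\rest e^{-1}[A_\delta]$. Suppose none of these $\delta$ is in $S'$. By Fodor's lemma there is one $\delta'\in S'$ such that $e[B_{\delta'}]\cap A_\delta$ is infinite for $\lambda$ many $\delta$. But $e[B_{\delta'}]$ has at most $\kappa^{\aleph_0}=\kappa$ countable subsets, contradicting (B).]

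\medskip
For $\delta\in S'$, a \emph{$\delta$-selector} is a subset of $B_\delta$ on which $e_\delta$ is one-to-one. By (a), selectors for different $\delta$ have finite intersection.

Suppose that a $\delta$-selector $C_\delta$ is given for each $\delta\in v$, and that $w\subseteq\lambda$. We say that $v$ is \emph{free over $w$} if $v$ has a well ordering $\prec$ for which every set
\[
C_\delta\cap\Big(w\cup\bigcup_{\delta'\prec\delta}C_{\delta'}\Big)
\]
is finite. This property survives shrinking $v$ or $w$. It also survives adding to $w$ a set which meets each $C_\delta$, $\delta\in v$, in a finite set.

A condition $p\in P$ consists of the following.
\begin{enumerate}
\item[$(\alpha)$] An ordinal $\gamma^p<\kappa$, a set $u^p\in[\lambda]^{<\kappa}$, and points $x^p_\alpha\in K^{\gamma^p}$ for $\alpha\in u^p$.
\item[$(\beta)$] A set $v^p\in[S']^{<\kappa}$ and, for $\delta\in v^p$, a $\delta$-selector $C^p_\delta\subseteq u^p$, with a topology induced by an injection into some $K^\varepsilon$, $\varepsilon<\kappa$.
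\end{enumerate}
We demand:
\begin{enumerate}
\item[$(\gamma)$] $\alpha\mapsto x^p_\alpha$ is continuous on each $C^p_\delta$;
\item[$(\delta)$] $v^p$ is free over $\emptyset$.
\end{enumerate}
Let $p\le q$ if $\gamma^p\le\gamma^q$, $u^p\subseteq u^q$, $v^p\subseteq v^q$, $x^p_\alpha\subseteq x^q_\alpha$ for $\alpha\in u^p$, $C^p_\delta=C^q_\delta$ as spaces for $\delta\in v^p$, and
\[
v^q\setminus v^p\text{ is free over }u^p.
\]
Concatenating well orderings shows that $\le$ is transitive. Since $|K^{<\kappa}|=\kappa$, we have $|P|\le\lambda^{<\kappa}$.

\step1 If $p\in P$ and $v\subseteq v^p$ is free over $w$, then every function $w\to K^\varepsilon$ extends to a function $\lambda\to K^\varepsilon$ which is continuous on $C^p_\delta$ for all $\delta\in v$.
\why Proceed along the well ordering. When $C^p_\delta$ is reached, only finitely many of its points have values. A function from a finite subset of $C^p_\delta$ to $K$ has a continuous extension, because $C^p_\delta$ is Tychonoff, and is zero-dimensional if $K=\{0,1\}$. Apply this in each coordinate.]

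\step2 The natural union of an increasing continuous sequence $\langle p_i:i<j\rangle$, with $j<\kappa$ limit, is a condition above every $p_i$. Hence $P$ adds no sequences of ordinals of length $<\kappa$.
\why By continuity, the indices $\delta$ which do not belong to $v^{p_i}$ are divided among the sets $v^{p_{k+1}}\setminus v^{p_k}$, $k\ge i$. Concatenate their well orderings.]

\medskip
A condition can be extended by adding points and coordinates with value $0$. So the generic filter gives points $x_\alpha\in K^\kappa$ for $\alpha<\lambda$. Let $X=\{x_\alpha:\alpha<\lambda\}$.

\step3 The $x_\alpha$ are distinct. If $\delta\in v^p$, then $p$ forces that $\alpha\mapsto x_\alpha$ is continuous on $C^p_\delta$ and maps it onto a closed subset of $X$.
\why Continuity follows from $(\gamma)$. By $(*)_1$, any condition has an extension with a new coordinate separating two given points. If $q\ge p$ and $\alpha\in u^q\setminus C^p_\delta$, then $v^q\setminus\{\delta\}$ is free over $C^p_\delta\cup\{\alpha\}$. So we can add a coordinate which is $0$ on $C^p_\delta$ and $1$ at $\alpha$.]

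\medskip
Call $N\prec(H(\chi),\in)$ \emph{good} if $|N|=\kappa$, $\kappa\subseteq N$, ${}^{<\kappa}N\subseteq N$, and the objects fixed so far belong to $N$. Let $q\rest N$ be obtained from $q$ by intersecting $u^q$ and $v^q$ with $N$.

\step4 Let $N$ be good.
\begin{enumerate}
\item[(a)] If $\delta\in S'\cap N$ then $B_\delta\subseteq N$. If $\delta\in S'\setminus N$ then every $\delta$-selector meets $N$ in a finite set.
\item[(b)] $q\rest N\in P\cap N$ for every $q\in P$. If $p\in N$ and $p\le q$, then $p\le q\rest N$.
\end{enumerate}
\why A countably infinite $\delta$-selector included in $N$ belongs to $N$, and $\delta$ is definable from it. The rest follows from the closure of $N$.]

\step5 Let $N$ be good and $q\rest N\le p\in N$. Suppose that $w\subseteq u^q\setminus N$ meets each $C^q_\delta$ in a finite set, and that $x^q_\alpha\subseteq t_\alpha\in K^{\gamma^p}$ for $\alpha\in w$. Then there is $r\ge p,q$ such that
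\[
\gamma^r=\gamma^p,\quad u^r=u^p\cup u^q,\quad v^r=v^p\cup v^q,\quad x^r_\alpha=t_\alpha\ \text{ for }\alpha\in w.
\]
\why By $(*)_4$, the set $v=v^q\setminus N=v^q\setminus v^p$ is free over $u^p\cup w$. On the coordinates below $\gamma^q$, the conditions $p$ and $q$ agree where both are defined, and we take their union. On $[\gamma^q,\gamma^p)$ the values are prescribed on $u^p\cup w$, and we extend them by $(*)_1$ applied to $v$. This gives a condition $r\ge p$. Finally $v^p\setminus v^q$ is free over $u^q\cap N$ and its selectors lie in $N$. So it is free over $u^q$, and $r\ge q$.]

\step6 $P$ satisfies the $\kappa^+$-c.c.
\why Let a maximal antichain belong to a good $N$. For any $q$, some $p\in N$ extends both $q\rest N$ and a member of the antichain lying in $N$. By $(*)_5$ that member is compatible with $q$. So the antichain is included in $N$.]

\medskip
We turn to $\boxtimes$. By $(*)_2$ we may fix $Y\subseteq K^\varepsilon$ in $V$. Let $p^*$ force that $\dot I$ is an unbounded subset of $\lambda$. For $t\in K^{<\kappa}$, let $\dot I_t$ name $\{\alpha\in\dot I:t\subseteq x_\alpha\}$.

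\step7 There are $q_0\ge p^*$ and $t_0\in K^{\gamma^{q_0}}$ such that $q_0$ forces $\dot I_t$ to be unbounded for every $t\in K^{<\kappa}$ extending $t_0$.
\why Otherwise $p^*$ forces that every member of $K^{<\kappa}$ has an extension $t$ with $\dot I_t$ bounded. By $(*)_6$ there is $\beta<\lambda$ such that $p^*$ forces each bounded $\dot I_t$ to be included in $\beta$. Take a good $N$ containing $p^*,\dot I,\beta$. Choose $q\ge p^*$ and $\alpha\in u^q\setminus(N\cup\beta)$ such that $q\Vdash\alpha\in\dot I$. In $N$ find $p\ge q\rest N$ and $t\supseteq x^q_\alpha$, of length at most $\gamma^p$, such that $p\Vdash\dot I_t\subseteq\beta$. By $(*)_5$ with $w=\{\alpha\}$, some common extension of $p$ and $q$ forces $t\subseteq x_\alpha$, a contradiction.]

\step8 There are pairwise disjoint sets $B^\xi\in[\lambda]^{\le\kappa}$ and good models $N_\xi\ni q_0,\dot I,B^\xi$, for $\xi<\lambda$, such that:
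\begin{enumerate}
\item[(a)] $q_0$ forces $\dot I_t\cap B^\xi\neq\emptyset$ for every $t\in K^{<\kappa}$ extending $t_0$;
\item[(b)] $B^\xi\cap N_\zeta=\emptyset$ for $\xi\ne\zeta$.
\end{enumerate}
\why By $(*)_6$ and $(*)_7$ there are sets satisfying (a) above any given ordinal $<\lambda$. Choose $\lambda$ disjoint ones, and the models. For each $\zeta$, at most $\kappa$ of the $B^\xi$ meet $N_\zeta$. Since $\kappa^+<\lambda$, Hajnal's theorem \cite{Ha} says that a set mapping $\lambda\to[\lambda]^{\le\kappa}$ has a free set of cardinality $\lambda$. Pass to such a set and renumber.]

\medskip
Apply $(*)_0$(b) to the function with value $\xi$ on $B^\xi$, getting $\delta\in S'$. Then $B_\delta=\bigcup_{\xi\in A_\delta}B^\xi$. By $(*)_4$(a) and $(*)_8$, $\delta$ belongs to no $N_\xi$. In particular $\delta\notin v^{q_0}$. List $A_\delta$ without repetitions as $\{\xi_i:i<\theta\}$.

\step9 There are increasing continuous sequences $\langle q_i:i\le\theta\rangle$ and $\langle t_i:i\le\theta\rangle$, starting with $q_0$ and $t_0$, and there are $p_i\in P\cap N_{\xi_i}$ and $\alpha_i\in B^{\xi_i}\cap u^{p_i}$ for $i<\theta$, such that:
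\begin{enumerate}
\item[(a)] $t_i\in K^{\gamma^{q_i}}$, and $x^{q_i}_{\alpha_j}=t_i$ for $j<i$;
\item[(b)] $q_0\le p_i\le q_{i+1}$ and $p_i\Vdash\alpha_i\in\dot I$;
\item[(c)] $\delta\notin v^{q_i}$.
\end{enumerate}
\why At limits take unions. Given $q_i$ and $t_i$, use $(*)_8$(a) inside $N_{\xi_i}$ to find $p_i\ge q_i\rest N_{\xi_i}$ and $\alpha_i\in B^{\xi_i}\cap u^{p_i}$ with $p_i\Vdash\alpha_i\in\dot I_{t_i}$. Let $t_{i+1}=x^{p_i}_{\alpha_i}$. The set $w=\{\alpha_j:j<i\}$ is disjoint from $N_{\xi_i}$. It is a $\delta$-selector, so by (c) it meets each selector of $q_i$ in a finite set. Now $(*)_5$ gives $q_{i+1}$, with the value $t_{i+1}$ at all points of $w$.]

\medskip
Choose $C\subseteq\{\alpha_i:i<\theta\}$ and a bijection $y:C\to Y$, and give $C$ the topology induced by $y$. As $C$ is a $\delta$-selector, $v^{q_\theta}$ is free over $C$. By $(*)_1$ we can append $\varepsilon$ coordinates to $q_\theta$, preserving $(\gamma)$, so that each $\alpha\in C$ receives the value $t_\theta{}^\frown y(\alpha)$. Let $r$ be the result, with $\delta$ added to $v^{q_\theta}$ and $C^r_\delta=C$. Listing $\delta$ first shows that $r\in P$.

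We do not claim that $r\ge q_\theta$, but $r\ge p_i$ for every $i$. Indeed, $C\cap u^{p_i}\subseteq\{\alpha_i\}$, and $v^{q_\theta}\setminus v^{p_i}$ is free over $u^{p_i}\cup C$, so again we list $\delta$ first. Thus $r\ge p^*$ and $r\Vdash C\subseteq\dot I$. By $(*)_3$, $r$ forces that $\alpha\mapsto x_\alpha$ is continuous on $C$, with range closed in $X$. Its composition with the projection to the appended coordinates is $y$, so it is an embedding. This proves $\boxtimes$.
\end{proof}

\section{The optimal example, from a supercompact}

In \cite[Conclusion 2.4]{Sh668} Shelah obtains CH together with a zero-dimensional $X$ of cardinality $\aleph_{\omega+1}$ such that $X\to({}^\omega2)^1_{\aleph_0}$. We start from the same ground model, due to Hajnal, Juh\'asz and Shelah \cite{HJS1}; a proof is also given in \cite[\S2]{HJS2}, taking $\varrho=\aleph_0$.

\begin{fact}\label{hjs}
If a supercompact cardinal is consistent, then so is GCH together with clause {\rm(B)} of \ref{force} for $\lambda=\aleph_{\omega+1}$ and $\theta=\aleph_1$.
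\end{fact}

\begin{conclusion}\label{con}
Let $1\le n<\omega$, and let $K$ be $\{0,1\}$ or $[0,1]$. If a supercompact cardinal is consistent, then so is the conjunction of:
\begin{enumerate}
\item[(a)] $2^{\aleph_k}=\aleph_{\omega+1}$ for $n\le k<\omega$, and GCH holds at all other infinite cardinals;
\item[(b)] there is $X\subseteq K^{\omega_n}$ of cardinality $\aleph_{\omega+1}$, every subset of which of cardinality $\aleph_{\omega+1}$ includes a copy of $K^\omega$.
\end{enumerate}
In particular, for $n=1$ and $K=\{0,1\}$, we get the consistency of
\[
\mathrm{CH}\ +\ 2^{\aleph_1}=\aleph_{\omega+1}\ +\ \{0,1\}^{\omega_1}\to({}^\omega2)^1_{\aleph_\omega}.
\]
\end{conclusion}

\begin{proof}
Start with \ref{hjs}, and arrange $\diamondsuit_S$ by \ref{diamond}. If $n\ge2$, apply \ref{force} with $\kappa=\aleph_n$; note that $|K^\omega|=\aleph_1=\theta$. Cardinals are preserved, (b) holds, and $2^\kappa\ge|X|=\lambda$. Since $|P|\le\lambda$ and $P$ adds no bounded subsets of $\kappa$, counting names gives (a).

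For $n=1$, take the model for $n=2$ and collapse $\aleph_2$ to $\aleph_1$ with countable conditions. This forcing has cardinality $\aleph_2$, so $\lambda$ is still $\aleph_{\omega+1}$ and (a) holds. Every subset of $X$ of cardinality $\lambda$ includes one of the same cardinality from before the collapse. No reals are added, so the old copies of $K^\omega$ remain copies of $K^\omega$. Finally, the set of coordinates now has cardinality $\aleph_1$.
\end{proof}

\begin{remark}
For $n=1$ the parameters are optimal. A Hausdorff space of cardinality $\le\cc^{+\omega}$ splits; this is known (see \cite{BSS}, \cite{HJS1}, \cite{We}), and is Case 1 in the proof of \ref{main}. So $|X|$ cannot be smaller. Nor can the weight, since a second countable Hausdorff space has at most $\cc$ points. With $\aleph_{\omega+1}$ colours the cube has a one-to-one colouring. That clause (a) cannot be replaced by GCH is shown next.
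\end{remark}

\section{The positive answer under GCH}

At the start of \cite[\S3]{Sh668} Shelah asks what becomes of the problem if GCH is required. Weiss proved that every Hausdorff space has a partition into two sets including no Cantor set, assuming square and cardinal arithmetic at singular cardinals of countable cofinality; see \cite{We}, and also \cite{HJS1} and \cite[\S10]{SS}. Shelah \cite[\S3]{Sh460} has positive results when the continuum is large. To our knowledge, all earlier results which allow CH and spaces of arbitrary cardinality use a relative of square, and these principles fail in the model of \ref{hjs}. We show that cardinal arithmetic is enough.

A space is \emph{functionally Hausdorff} if continuous real functions separate its points. This includes all Tychonoff spaces, hence all compact Hausdorff spaces.

\begin{theorem}\label{main}
The space $X$ splits in each of the following cases.
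\begin{enumerate}
\item[(A)] $X$ is functionally Hausdorff, and every limit cardinal $\nu$ with $\cc<\nu\le|X|$ is a strong limit.
\item[(B)] $X$ is metrizable, and $\nu^{\aleph_0}<\nu^{+\omega}$ whenever $\nu>\cc$, $\cf(\nu)=\aleph_0$ and $\nu^{+\omega}\le|X|$.
\item[(C)] $X$ is Hausdorff, $|X|\le\cc^{+\omega^2}$, and every limit cardinal $\nu$ with $\cc<\nu\le|X|$ is a strong limit.
\end{enumerate}
\end{theorem}

\begin{conclusion}
1) Under GCH every compact Hausdorff space splits, so Arhangel'skii's problem has a positive answer.

2) If some Tychonoff space does not split, then $2^\theta\ge\theta^{+\omega+1}$ for some infinite $\theta$. By \ref{con}, this bound is sharp.

3) Under SCH every metrizable space splits. In ZFC, every metrizable space of cardinality $<\cc^{+\omega\cdot2}$ splits.

4) If $\aleph_\omega$ is a strong limit, then every Hausdorff space of cardinality $\aleph_{\omega+1}$ splits.
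\end{conclusion}

\begin{proof}
These are cases of \ref{main}. For (2), an uncountable limit cardinal which is not a strong limit gives an infinite $\theta$ with $2^\theta\ge\theta^{+\omega}$, and equality is excluded by K\"onig's theorem.
\end{proof}

In particular, in the model of \ref{hjs} the almost disjoint family exists and the compact space does not. So the forcing in \ref{force} cannot be replaced by an implication in ZFC.

We prove \ref{main} by induction on $|X|$, for a stronger statement involving Baire category. Polish spaces are assumed nonempty. We write $\scl(A)$ for the least sequentially closed set including $A$. In a Hausdorff space $|\scl(A)|\le|A|^{\aleph_0}$. The preimage of a sequentially closed set under a continuous map from a Polish space is closed.

\begin{definition}
1) A function $\varphi$ on a space $X$ is \emph{tame} if, for every Polish $Z$ and every continuous $f:Z\to X$, the function $\varphi\circ f$ is constant on a non-meagre Borel set.

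2) $X$ is \emph{decomposable} if it carries a tame function whose fibres have cardinality $\le\cc$.
\end{definition}

Tameness is preserved by restriction to a subspace, by composition with a continuous map on the right, and by composition with any map on the left.

\begin{observation}\label{tame}
1) If $\varphi_m$, $m<\omega$, are tame on $X$, and $f:Z\to X$ is continuous with $Z$ Polish, then there is a dense $G_\delta$ subset of $Z$ on which every $\varphi_m\circ f$ is locally constant.

2) If $\rho$ is tame on $X$ and $\varphi_\beta$ is tame on $\rho^{-1}\{\beta\}$ for each value $\beta$, then $x\mapsto(\rho(x),\varphi_{\rho(x)}(x))$ is tame. So if the fibres of $\rho$ are decomposable, then so is $X$.

3) If $X$ is the union of a well ordered increasing chain of sequentially closed sets $X_\beta$, then $\rho(x)=\min\{\beta:x\in X_\beta\}$ is tame.

4) A decomposable Hausdorff space splits.
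\end{observation}

\begin{proof}
1) Fix $m$. Take a maximal disjoint family of nonempty open sets, each having a dense $G_\delta$ subset on which $\varphi_m\circ f$ is constant. Open subsets of $Z$ are Polish, so the family has dense union. Unite the $G_\delta$ sets, and then intersect over $m$.

2) Given $f$, the function $\rho\circ f$ has a constant value $\beta$ on a dense $G_\delta$ subset $G$ of some nonempty open set. Apply the tameness of $\varphi_\beta$ to $f\rest G$.

3) The values $\beta$ of $\rho\circ f$ index a strictly increasing well ordered chain of closed sets $f^{-1}[X_\beta]$ in a second countable space. So there are countably many values, and each is taken on a Borel set. One of these sets is non-meagre.

4) A non-meagre Borel subset of ${}^\omega2$ includes a Cantor set. So every Cantor set in $X$ includes one lying in a single fibre. Each fibre includes at most $\cc$ Cantor sets, since each of them is the closure of a countable subset. Colour each fibre separately by Bernstein's recursion: run through the pairs (Cantor set, colour), each time giving that colour to a fresh point of that set.
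\end{proof}

\begin{context}\label{ctx}
From now on $\mu$ denotes a cardinal such that $\cf(\mu)=\aleph_0$ and $\nu^{\aleph_0}<\mu$ for all $\nu<\mu$; so $\mu>\cc$. Let $\langle\kappa_n:n<\omega\rangle$ be an increasing sequence of infinite cardinals with supremum $\mu$. A set is \emph{small} if it has cardinality $<\mu$. In a Hausdorff space the sequential closure of a small set is small. We give ${}^\omega\mu$ the product of the discrete topologies.
\end{context}

\begin{definition}
A Hausdorff space $X$ is \emph{$\mu$-coded} if for every nonempty $L\in[X]^{\le\mu}$ there are tame functions $\varphi_m:\scl(L)\to\mu$, $m<\omega$, such that $\varphi(x)=\langle\varphi_m(x):m<\omega\rangle$ satisfies:
\[
\text{if $F\subseteq{}^\omega\mu$ is small, then $L\cap\scl(\varphi^{-1}[F])$ is small.}
\]
\end{definition}

\begin{claim}\label{coded}
$X$ is $\mu$-coded in each of the following cases.
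\begin{enumerate}
\item[(A)] $X$ is functionally Hausdorff, $\mu$ is a strong limit, and $[0,1]^\nu$ is decomposable for every $\nu<\mu$.
\item[(B)] $X$ is metrizable.
\item[(C)] $X$ is Hausdorff, and $\mu$ is a strong limit of the form $\sigma^{+\omega}$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $L$. Any small set of values will be identified with a subset of $\mu$.

(A) Choose a continuous $\pi:X\to[0,1]^\mu$ which is one-to-one on $L$. Let $\psi_m$ witness that the small space $[0,1]^{\kappa_m}$ is decomposable, and put $\varphi_m(x)=\psi_m(\pi(x)\rest\kappa_m)$. A value of $\varphi(x)$ leaves at most $\cc^{\aleph_0}=\cc$ possibilities for $\pi(x)$. So if $F$ is small, then $F'=\scl(\pi[\varphi^{-1}[F]])$ is small. Now $\pi^{-1}[F']$ is sequentially closed, includes $\varphi^{-1}[F]$, and meets $L$ in a small set.

(B) Fix a metric and list $L$ as $\{l_\xi:\xi<\mu\}$. Let $\varphi_m(x)$ be the least $\xi$ such that $x$ is at distance $<2^{-m}$ from $l_\xi$. For continuous $f$, the least value of $\varphi_m\circ f$ is taken on an open set, so $\varphi_m$ is tame. Also $\varphi$ is one-to-one.

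(C) Replacing $\sigma$ by $2^\sigma$, we may assume $\sigma^{\aleph_0}=\sigma$. Choose pairs $(U^0_\xi,U^1_\xi)$, $\xi<\mu$, of disjoint open sets such that any two points of $L$ are separated by one of the pairs. For $x\in X$ and $\nu\le\mu$ let
\[
Q_\nu(x)=\{y\in{}^\nu2:\ y(\xi)=i\text{ whenever }\xi<\nu,\ i<2\text{ and }x\in U^i_\xi\}.
\]
These sets are nonempty, and the $Q_\mu(l)$, $l\in L$, are pairwise disjoint. Call $H\subseteq{}^\nu2$ \emph{stable} if it is closed under the coordinatewise $\liminf$ of $\omega$-sequences. Let $X_H=\{x:Q_\nu(x)\cap H\ne\emptyset\}$. If $x_k\to x$ and $y_k\in Q_\nu(x_k)$, then $\liminf_k y_k\in Q_\nu(x)$. So $X_H$ is sequentially closed when $H$ is stable.

For small stable $H\subseteq{}^\nu2$ we define a tame function $\psi_H$ on $X_H$, such that $\psi_H(x)$ is a subset of $H$ of cardinality $\le\sigma$ which meets $Q_\nu(x)$. If $|H|\le\sigma$, let $\psi_H(x)=H$. If $|H|=\sigma^{+k+1}$, then $H$ is the union of an increasing chain of stable sets $H_\beta$ of cardinality $\le\sigma^{+k}$. Let $\psi_H(x)=\psi_{H_\beta}(x)$ for the least $\beta$ with $x\in X_{H_\beta}$. This is tame by \ref{tame}(2),(3).

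Let $\varphi_m$ be the restriction to $\scl(L)$ of $\psi_H$ for $H={}^{\kappa_m}2$. It has a small set of values. Given a small set $F$ of values of $\varphi$, extend by zeros all members of all the sets $s(m)$, for $s\in F$ and $m<\omega$. The resulting elements generate a small stable $H^*\subseteq{}^\mu2$. If $\varphi(x)\in F$, choose $y_m\in\varphi_m(x)\cap Q_{\kappa_m}(x)$; the $\liminf$ of their extensions by zeros lies in $H^*\cap Q_\mu(x)$. Thus $\scl(\varphi^{-1}[F])\subseteq X_{H^*}$, and $|L\cap X_{H^*}|\le|H^*|$.
\end{proof}

The following lemma takes the place of square. It is proved in \S4.

\begin{lemma}\label{stepup}
If $X$ is $\mu$-coded and $\mu<|X|<\mu^{+\omega}$, then $X$ carries a tame function whose fibres have cardinality $<|X|$.
\end{lemma}

\begin{proof}[Proof of \ref{main}]
In each of the three cases we show, by induction on $\lambda=|X|$, that $X$ is decomposable. This suffices by \ref{tame}(4). It is trivial for $\lambda\le\cc$, so let $\lambda>\cc$. The hypotheses pass to subspaces. So by \ref{tame}(2) it is enough to find a tame function with fibres of cardinality $<\lambda$.

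\smallskip\noindent\underline{Case 1}: $\nu^{\aleph_0}<\lambda$ for all $\nu<\lambda$.

List $X$ as $\{x_\alpha:\alpha<\lambda\}$ and apply \ref{tame}(3) to $X_\beta=\scl\{x_\alpha:\alpha<\beta\}$. This is the classical argument. It uses only that $X$ is Hausdorff, and it covers every $\lambda$ with $\cc<\lambda\le\cc^{+\omega}$.

\smallskip\noindent\underline{Case 2}: Otherwise.

Let $\mu<\lambda$ be least with $\mu^{\aleph_0}\ge\lambda$. By minimality $\nu^{\aleph_0}<\mu$ for all $\nu<\mu$. Hence $\cf(\mu)=\aleph_0$, as otherwise $\mu^{\aleph_0}=\mu$. So $\mu$ is as in \ref{ctx}. If $\mu^{+\omega}\le\lambda$, each of the three hypotheses gives $\mu^{\aleph_0}<\mu^{+\omega}\le\lambda$, which is impossible. Hence $\lambda<\mu^{+\omega}$.

Now $X$ is $\mu$-coded by \ref{coded}. In case (A), $\mu$ is a strong limit, so the cubes $[0,1]^\nu$ with $\nu<\mu$ have cardinality $<\lambda$ and are decomposable by the induction hypothesis. In case (C), $\mu$ is a limit cardinal strictly between $\cc$ and $\cc^{+\omega^2}$, so it has the form $\sigma^{+\omega}$. Lemma \ref{stepup} finishes the proof.
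\end{proof}

\section{Doing without square}

The obstacle to \ref{stepup} is a Cantor set whose points enter a continuous chain of models a few at a time, along a ladder of type $\omega_1$. Square-like principles exclude this by covering the countable parts of the ladder by small sets in the models. We shall obtain such covers from the points of the Cantor set themselves.

The idea that a suitably chosen branch of a perfect tree reveals information about the whole tree comes from the basis theorem of Groszek and Slaman \cite{GS}. Their theorem concerns reals and is not used here.

\begin{context}
Let $\mu$ be as in \ref{ctx}, and let $\mu<\lambda<\mu^{+\omega}$, say $\lambda=\theta^+$. Call $M\prec(H(\chi),\in)$ \emph{suitable} if $\lambda$ and $\langle\kappa_n:n<\omega\rangle$ belong to $M$ and $M\cap\lambda$ is an ordinal. Then every member of $M$ of cardinality $<\lambda$ is a subset of $M$.
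\end{context}

We use the standard fact, proved by induction on $k$, that $[\mu^{+k}]^{\le\mu}$ has a cofinal subfamily of cardinality $\le\mu^{+k}$.

\begin{observation}\label{cover}
Let $M$ be suitable, $A\in M$ and $|A|<\lambda$.

1) Every $B\in[A]^{\le\mu}$ is included in a member of $M\cap[A]^{\le\mu}$.

2) If $h$ is any partial function on a Polish space and $h^{-1}[A]$ is non-meagre, then $h^{-1}[F]$ is non-meagre for some small $F\subseteq A$ in $M$.
\end{observation}

\begin{proof}
1) $M$ contains a cofinal subfamily of $[A]^{\le\mu}$ of cardinality $<\lambda$, and so includes it.

2) The range of $h$ has cardinality $\le\cc$. By (1), its intersection with $A$ is covered by a member of $M\cap[A]^{\le\mu}$. That member is a countable union of small members of $M$.
\end{proof}

\begin{lemma}\label{key}
Assume
\begin{enumerate}
\item[(a)] $M$ is suitable, $W\in M$, $W\subseteq{}^\omega\mu$ and $|W|\le\lambda$;
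\item[(b)] $Z$ is Polish and $g:Z\to{}^\omega\mu$ is continuous;
\item[(c)] $H=g^{-1}[W\cap M]$ is non-meagre.
\end{enumerate}
Then $g^{-1}[F]$ is non-meagre for some small $F\in M$, $F\subseteq{}^\omega\mu$.
\end{lemma}

\begin{proof}
Suppose not. Replacing $Z$ by an open subset, we may assume that $H$ is non-meagre in every nonempty open set. Let $\delta=M\cap\lambda$. In $M$, list $W$ as $\{w_\alpha:\alpha<\lambda\}$, allowing repetitions, and put $W_\gamma=\{w_\alpha:\alpha\le\gamma\}$. Then $W\cap M=\bigcup_{\gamma<\delta}W_\gamma$. By \ref{cover}(2), $g^{-1}[W_\gamma]$ is meagre for every $\gamma<\delta$. Hence
\[
\cf(\delta)>\aleph_0.
\]

A \emph{frame} is an increasing sequence $\bar T=\langle T_n:n<\omega\rangle$ of subsets of ${}^{<\omega}\mu$, each closed under initial segments, with $|T_n|\le\kappa_n$. Write $\bar T\le^*\bar T'$ if $T_n\subseteq T'_n$ for all large $n$. Any $\mu$ frames $\bar T^i$, $i<\mu$, have an upper bound, namely $\langle\bigcup_{i<\kappa_n}T^i_n:n<\omega\rangle$.

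A frame $\bar T$ \emph{captures} $x\in{}^\omega\mu$ if $x$ is a branch of some $T_n$. Each $T_n$ has a small set of branches. So if $\bar T\in M$, the set of $z$ for which $\bar T$ captures $g(z)$ is meagre. The \emph{pattern} of $x$ over $\bar T$ is the function $d(x,\bar T):\omega\to\omega+1$ given by
\[
d(x,\bar T)(n)=|\{k<\omega:x\rest k\in T_n\}|.
\]
If $\bar T\le^*\bar T'$, then $d(x,\bar T)\le^* d(x,\bar T')$, where for functions $\le^*$ is eventual domination.

\step1 There is in $M$ a sequence $\langle\bar T^\alpha:\alpha<\lambda\rangle$ of frames such that each member of $W$ is captured by one of them, and any $\le\mu$ of them have an upper bound among them.
\why Start with one frame for each member of $W$. Given a family of at most $\lambda$ frames, add an upper bound for each member of a cofinal collection, of cardinality $\le\lambda$, of its subsets of cardinality $\le\mu$. Repeat this $\mu^+$ times, taking unions at limits. By elementarity the result can be found in $M$.]

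\step2 If $A$ is a bounded subset of $\delta$ and $|A|\le\cc$, then for some $\gamma<\delta$ the frame $\bar T^\gamma$ is an upper bound of $\{\bar T^\alpha:\alpha\in A\}$.
\why Cover $A$ by \ref{cover}(1), and apply $(*)_1$ in $M$.]

\medskip
For $x\in{}^\omega\mu$, record where new patterns appear:
\[
E_0(x)=\{\alpha<\lambda:\ d(x,\bar T^\alpha)\ne d(x,\bar T^{\alpha'})\text{ for all }\alpha'<\alpha\}.
\]
Let $E(x)$ be the closure of $E_0(x)$ in the order topology of $\lambda$. There are only $\cc$ patterns, so $|E(x)|\le\cc$. If $x\in M$, then $E(x)\in M$.

\step3 For every $\beta<\delta$ there is $\gamma\in[\beta,\delta)$ such that $E_0(g(z))$ meets $[\beta,\gamma]$ for comeagre many $z$.
\why The set $R=\{g(z)\rest k:z\in Z,\ k<\omega\}$ is countable, since $Z$ is separable. For all $z$, the pattern of $g(z)$ over a frame $\bar T$ is determined by $z$ and the trace $\langle T_n\cap R:n<\omega\rangle$. There are at most $\cc$ traces. Apply $(*)_2$ to representatives of the traces which occur below $\beta$. We get a frame $\bar T\in M$ such that
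\[
d(g(z),\bar T^\alpha)\le^* d(g(z),\bar T)\qquad\text{for all $z\in Z$ and all $\alpha<\beta$.}\tag{$\dagger$}
\]
Choose a countable set $D\subseteq H$, dense in $Z$, such that $\bar T$ captures no point of $g[D]$. Each point of $g[D]$ lies in $W\cap M$, so it is captured by some $\bar T^\alpha$ with $\alpha<\delta$. By $(*)_2$ and $\cf(\delta)>\aleph_0$, there is $\gamma<\delta$ such that $\bar T^\gamma$ captures all the points of $g[D]$.

Fix $m<\omega$ and $z_0\in D$. Choose $n\ge m$ such that $g(z_0)$ is a branch of $T^\gamma_n$. The number $k=d(g(z_0),\bar T)(n)$ is finite, and $g(z_0)\rest k\in T^\gamma_n\setminus T_n$. For all $z$ in a neighbourhood of $z_0$ we have $g(z)\rest k=g(z_0)\rest k$, and therefore
\[
d(g(z),\bar T^\gamma)(n)>d(g(z),\bar T)(n).
\]
So for each $m$, the set of $z$ satisfying this inequality for some $n\ge m$ includes a dense open set. Hence comeagre many $z$ satisfy it for infinitely many $n$. For such $z$, by $(\dagger)$, the pattern $d(g(z),\bar T^\gamma)$ does not occur below $\beta$. Its first occurrence is in $[\beta,\gamma]$.]

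\step4 The set
\[
\Gamma=\{\gamma<\delta:\ \gamma\in E(g(z))\text{ for comeagre many }z\}
\]
is unbounded in $\delta$. Every countable subset of $\Gamma$ is included in $E(x)$ for some $x\in W\cap M$.
\why Given $\beta_0<\delta$, use $(*)_3$ to choose $\beta_0<\beta_1<\cdots<\delta$ such that, for each $k$, the set $E_0(g(z))$ meets $[\beta_k,\beta_{k+1})$ for comeagre many $z$. Then $\sup_k\beta_k<\delta$, and $\sup_k\beta_k\in\Gamma$ because the sets $E(g(z))$ are closed. The second statement holds because a countable intersection of comeagre sets meets $H$.]

\medskip
Fix in $M$ a sequence of surjections $e_\gamma:\theta\to W_\gamma$, $\gamma<\lambda$. For each $z\in H$ choose $\gamma_z\in\Gamma$ and $\xi_z<\theta$ with $g(z)=e_{\gamma_z}(\xi_z)$. By \ref{cover}(2) there is a small $b\subseteq\theta$ in $M$ such that
\[
H'=\{z\in H:\xi_z\in b\}
\]
is non-meagre. Let $D'$ be a countable dense subset of $H'$. By $(*)_4$ there is $x\in W\cap M$ with $\{\gamma_z:z\in D'\}\subseteq E(x)$. The set
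\[
F=\scl\{e_\gamma(\xi):\gamma\in E(x),\ \xi\in b\}
\]
is small and belongs to $M$. Its preimage under $g$ is closed and includes $D'$, so it includes $H'$. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of \ref{stepup}]
Let $\lambda=|X|$. We first show:

\smallskip
\noindent$\boxplus$\ \ If $M$ is suitable and contains the space $X$, if $f:Z\to X$ is continuous with $Z$ Polish, and if $f^{-1}[X\cap M]$ is non-meagre, then there is a small $F\subseteq X$ in $M$ such that $f^{-1}[F]$ has nonempty interior.

\why List $X$ in $M$ as $\{x_\alpha:\alpha<\lambda\}$, and let $\delta=M\cap\lambda$. If $\cf(\delta)=\aleph_0$, then some $\{x_\alpha:\alpha<\beta\}$ with $\beta<\delta$ has non-meagre preimage. By \ref{cover}(2), so does some small member of $M$, and its sequential closure is as required.

So assume $\cf(\delta)>\aleph_0$. Passing to an open subset of $Z$, we may assume that $f^{-1}[X\cap M]$ is dense and non-meagre. Let $D$ be a countable subset of it which is dense in $Z$. By \ref{cover}(1) there is $L\in M\cap[X]^{\le\mu}$ with $f[D]\subseteq L$. Then $f[Z]\subseteq\scl(L)$. Let $\varphi\in M$ witness that $X$ is $\mu$-coded for $L$, and let $W$ be its range.

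By \ref{tame}(1), $\varphi\circ f$ is continuous on a dense $G_\delta$ set $G\subseteq Z$. It maps the non-meagre set $G\cap f^{-1}[X\cap M]$ into $W\cap M$. By \ref{key}, applied to the Polish space $G$, there is a small $F_0\subseteq{}^\omega\mu$ in $M$ such that $f^{-1}[\varphi^{-1}[F_0]]$ is non-meagre. Put $F_1=\scl(\varphi^{-1}[F_0])$. Then $f^{-1}[F_1]$ is closed and non-meagre, so it includes a nonempty open set $O$.

By the choice of $\varphi$, the set $F=\scl(L\cap F_1)$ is small. It belongs to $M$ and includes $f[D\cap O]$, hence it includes $f[O]$.]

\smallskip
Now take an increasing continuous chain $\langle M_\beta:\beta<\lambda\rangle$ of suitable models of cardinality $<\lambda$, each containing the space $X$, whose union includes $X$. Let $\rho(x)=\min\{\beta:x\in M_\beta\}$. Its fibres have cardinality $<\lambda$, and we check that it is tame.

Let $f:Z\to X$ be continuous, with $Z$ Polish. As $\lambda$ is regular and $\lambda>\cc$, there is a least $\beta$ for which $f^{-1}[X\cap M_\beta]$ is non-meagre. By $\boxplus$ there are a small $F\in M_\beta$ and a nonempty open $O$ with $f[O]\subseteq F\subseteq M_\beta$. If $\beta$ were a limit ordinal, $F$ would be a member, hence a subset, of an earlier model, contrary to the minimality of $\beta$. So $\beta$ is $0$ or a successor, and $\{z:\rho(f(z))<\beta\}$ is meagre. Thus $\rho\circ f$ equals $\beta$ on a dense $G_\delta$ subset of $O$.
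\end{proof}

\begin{remark}
Three questions are not settled here.

1) Does GCH imply that every Hausdorff space splits? By the proof of \ref{main}, it would suffice to prove \ref{coded}(C) for every strong limit $\mu$ of countable cofinality. The first case not covered is a space of cardinality $\aleph_{\omega^2+1}$ which is not functionally Hausdorff.

2) Does every metrizable space split, provably in ZFC? By \ref{main}(B), a counterexample needs $\nu^{\aleph_0}>\nu^{+\omega}$ for some $\nu>\cc$ of countable cofinality.

3) Is a negative answer to Arhangel'skii's problem consistent with the failure of CH? Theorem \ref{force} applies whenever its hypotheses hold with $\theta=\cc$. As in \cite{Sh668}, we do not know whether this is possible when $\cc>\aleph_1$.
\end{remark}

\end{document}
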